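\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
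\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\pr}{\mathsf p}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}

\begin{document}

\title{Semisimple random walks on arithmetic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exponential rate in the equidistribution theorem of Benoist and Quint for random walks on an irreducible arithmetic quotient $G/\Gamma$, when the Zariski closure of the walk is any non-normal semisimple subgroup without compact factor. Nothing is assumed about proximality, centralizers, intermediate subgroups, or the arithmetic nature of the steps.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which a random walk spreads over a homogeneous space. Let $\mathbf G<\SL_d$ be a connected, almost $\Q$-simple algebraic group such that $G=\mathbf G(\R)^\circ$ has no compact factor. Let $\Gamma$ have finite index in $G\cap\SL_d(\Z)$, and let $m_X$ be the Haar probability measure on $X=G/\Gamma$. The main example is the space of lattices $\SL_d(\R)/\SL_d(\Z)$. A probability measure $\mu$ on $G$ defines a random walk $x_n=g_n\cdots g_1x$ on $X$, whose law at time $n$ is $\mu^{*n}*\de_x$. We assume throughout that:
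\begin{enumerate}[label=(\alph*)]
\item $\int\|g\|^\eps\,d\mu(g)<\infty$ for some $\eps>0$;
\item the support of $\mu$ generates a Zariski dense subgroup of a connected semisimple subgroup $H<G$ without compact factor;
\item $H$ is not normal in $G$.
\end{enumerate}
When $G$ is simple, (c) only says that $\{1\}\ne H\ne G$. Give $X$ the distance induced by a right-invariant Riemannian metric on $G$. Let $\|f\|_{\rm Lip}$ be the sum of the supremum norm and the Lipschitz constant of $f$, and set
\[
\mathcal D_n(x)=\sup\bigl\{|\mu^{*n}*\de_x(f)-m_X(f)| : \|f\|_{\rm Lip}\le1\bigr\}.
\]

\begin{theorem}[Exponential equidistribution]\label{thm:easy}
Assume that the Lie algebra $\h$ of $H$ is spanned by matrices with algebraic entries. Let $x=g\Gamma$, where $g$ has algebraic entries. If $Hx$ is dense in $X$, then $\mathcal D_n(x)$ tends to zero exponentially fast.
\end{theorem}

This applies for instance to the lattice $x=\Z^3$ and any Zariski dense, finitely supported measure on the identity component of the orthogonal group of $x_1^2+x_2^2-\sqrt2x_3^2$.

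Benoist and Quint \cite{BQ1,BQ2,BQ3} proved the equidistribution of such walks in the sense of Ces\`aro, with no rate, and B\'enard \cite{Ben} removed the average for aperiodic measures. On the torus, a rate is given by the theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. He and de Saxc\'e \cite{HS} freed that theorem from its proximality assumption, and asked in \cite[\S6.4]{HS} for an analogue on the space of lattices. B\'enard and He \cite{BH1,BH2} obtained one when $G$ is simple and $H=G$, under arithmetic assumptions on $\mu$. In that case the only proper closed invariant sets are finite. When $H$ is smaller, one has to deal with its centralizer and with the closed orbits of all intermediate subgroups. To our knowledge, no rate was known for a finitely supported measure on a proper semisimple subgroup of a simple group.

Our main result holds for every starting point. By a \emph{module} we mean a representation $W$ of $\mathbf G$ defined over $\Q$, with no nonzero invariant vector, together with a $\Gamma$-stable lattice $W_\Z\subset W(\Q)$. For $x=g\Gamma$ we write $W_x=gW_\Z$. If a nonzero $p\in W_x$ lies in the space $W^H$ of $H$-fixed vectors, the walk is trapped in the closed orbit of $x$ under the stabilizer of $p$. Approximate versions of this are the only obstruction.

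\begin{theorem}[Quantitative equidistribution]\label{thm:main}
There exist a module $W$ and a constant $C>0$ such that the following holds for all $x\in X$, $n\ge0$ and $\de\in(0,1/2)$. If $\mathcal D_n(x)\ge\de$, then some nonzero $p\in W_x$ satisfies
\[
\|p\|\le\de^{-C}\quad\text{and}\quad \dist(p,W^H)\le\de^{-C}e^{-n/C}.
\]
\end{theorem}

The next statement has the form of \cite[Theorem~1.2]{HS}, with closed orbits in place of rational points. The height of a $\Q$-subgroup is the covolume of the integral points in its Lie algebra.

\begin{corollary}\label{cor:geom}
There is $C>0$ such that if $\mathcal D_n(g\Gamma)\ge\de$ and $n\ge C\log(\|g\|/\de)$, with $\de\in(0,1/2)$, then $g$ is within $e^{-n/C}$ of an element $g'$ such that $g'^{-1}Hg'$ lies in a proper $\Q$-subgroup $\mathbf M$ of height at most $(\|g\|/\de)^C$, whose orbit through $\Gamma$ is closed.
\end{corollary}

Call a set \emph{small} if its $\de$-neighborhood has measure at most $\de^\eps$. The proof runs as follows.
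\begin{enumerate}[label=(\arabic*)]
\item By mixing, it is enough to show that the walk ends in a given small set $Z$ with probability at most $\de^c$.
\item A long unipotent orbit rarely visits $Z$, unless it keeps some lattice vector short (Section~\ref{sc:unip}).
\item Suppose that the walk often ends in $Y\subset Z$. Running it from many points with the same steps, we find two trajectories that come very close and then drift apart. Both end in $Y$, and their endpoints differ by a unipotent element which depends polynomially on a random flag.
\item The law of that flag may have small dimension, but its convolution powers have almost full dimension (Section~\ref{sc:conv}). Together with (2), this shows that $Y$ meets a typical translate of itself in a much smaller set.
\item Hence the walk often ends in a much smaller subset of $Y$. After boundedly many repetitions this subset is empty, which is absurd (Section~\ref{sc:drift}).
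\end{enumerate}

No sum-product or projection theorem is used. Step (3) is a quantitative form of the exponential drift of \cite{BQ1,BQ2}. Step (5) replaces the minimal sets of Dani and Margulis \cite{DM}, and resembles Tao's entropy decrement \cite{Tao}. Step (4) adapts the multiscale central limit argument of Hochman \cite{Hoc}, see also Khalil \cite{Kh}, to a self-affine and nilpotent setting. Step (1) is in the spirit of Venkatesh \cite{Ven}.

Step (2) is a coarse effective form of Ratner's theorem \cite{Rat}. The effective results of Lindenstrauss, Mohammadi, Wang, Yang and Lin \cite{LMW,Yang,LMWY,Lin,LMY} do not cover all the unipotent directions produced by the drift, so we prove what we need. The proof uses Ratner's shearing, a comparison of Jacobians taken from Margulis and Tomanov \cite{MT}, and again the iteration of step (5).

\section{Diophantine points}\label{sc:dioph}

The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $G,\Gamma,\mu$ and, in Section~\ref{sc:unip}, on a fixed $\mathfrak{sl}_2$-triple. Constants implied by $\ll$ may also depend on the exponents named in the argument. They never depend on the scale $\de$, which is small in terms of all these exponents. We write $B(r)$ for the open ball of radius $r$ around the identity of $G$.

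All polynomial maps have degree at most $C$. We use freely Markov's inequality for their derivatives, and the Remez inequality \cite{BG}: a polynomial bounded by $1$ on a proportion $\beta$ of a convex body is bounded by $C\beta^{-C}$ on the whole body.

\subsection{Mixing and modules}
The strong spectral gap \cite{KM99,KS} gives, after smoothing,
\begin{equation}\label{eq:mix}
\Bigl|\int f(gx)f'(x)\,dm_X-m_X(f)m_X(f')\Bigr|\ll\|g\|^{-c}\|f\|_{\rm Lip}\|f'\|_{\rm Lip}\qquad(g\in G).
\end{equation}
The Lie algebra $\g$ of $G$ is a module, with lattice its integer matrices.

\begin{lemma}\label{lm:thick}
If $\g_x$ has no nonzero vector shorter than $r\le1/2$, then $g\mapsto gx$ is injective on $B(r^C)$, and $x$ has a representative of norm at most $r^{-C}$.
\end{lemma}
\begin{proof}
An element of the stabilizer of $x$ has an integral characteristic polynomial. If it is close to $1$, it is therefore unipotent, and $d!$ times its logarithm lies in $\g_x$. This gives the first claim. For the second, apply \eqref{eq:mix} to bump functions at $x$ and at $\Gamma$.
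\end{proof}

Fix a Cartan involution of $\g$ preserving $\h$, and give all representations compatible scalar products. For a module $W$, let $W^\wedge$ be the quotient of the exterior algebra of $W$ by its $G$-invariant vectors. It is a module, and $W$ is a direct summand of it. Let $G$ act on $\End\g$ by left multiplication through $\Ad$, and set $W_0=(\End\g)^\wedge$; it contains a copy of $\g$. We shall only use boundedly many of the modules $W_0,W_0^\wedge,W_0^{\wedge\wedge},\dots$, and we fix an integer $D\ge2\dim W+2$ for all of them.

For a nonzero subgroup $\Delta<W_x$, let $[\Delta]$ be the exterior product of a basis. If $[\Delta]$ is not $G$-invariant, it has a nonzero image in $W_x^\wedge$. Otherwise $\Delta$ spans a rational submodule $W'$, and
\begin{equation}\label{eq:faithful}
\|[\Delta]\|\gg1,\qquad \|w|_{W'}\|\gg\|w\|\quad(w\in\g).
\end{equation}
Indeed, $\g$ acts faithfully on $W'$ by $\Q$-simplicity, and the Hilbert--Schmidt norm of $w|_{W'}$ depends only on $w$ and the isomorphism class of $W'$.

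\subsection{Random matrix products}
Let $H=K\exp(\fa)N$ be an Iwasawa decomposition, and let $N(r)$ be the exponential of the ball of radius $r$ in $\fn=\mathrm{Lie}(N)$. In a representation $W$ of $H$, let $W^{(\chi)}$ be the sum of the irreducible subrepresentations with highest restricted weight $\chi$. Let $\pi_\chi$ be the orthogonal projection to the $\chi$-weight space of $W^{(\chi)}$, which is also its space of $N$-fixed vectors. Since $H$ has no compact factor, $W^{(0)}=W^H$. We write $p=\sum p^{(\chi)}=p^H+p^\perp$. If $\pi_\chi$ vanishes on $Np$ or on $Kp$, it vanishes on $Hp$, by the Bruhat or Iwasawa decomposition. Hence
\begin{equation}\label{eq:top}
\max_{n\in N(1)}\|\pi_\chi np\|\asymp\max_{k\in K}\|\pi_\chi kp\|\asymp\|p^{(\chi)}\|.
\end{equation}

Let $g_1,g_2,\dots$ be independent with law $\mu$. For $k\in K$, write $g_t\cdots g_1k=k_te^{\si_t}n_t$. The Lyapunov vector $\la$ of $\mu$ lies in the open Weyl chamber \cite[Theorem~10.9]{BQbook}. The large deviation estimates (\cite[Chapter~13]{BQbook}, \cite[\S3.3]{HS}) say that for each $\eps>0$, the events
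\begin{equation}\label{eq:LD}
\|\si_t-t\la\|>\eps t,\qquad \|g_t\cdots g_1p^{(\chi)}\|<e^{(\chi(\la)-\eps)t}\|p^{(\chi)}\|
\end{equation}
have exponentially small probability, uniformly in $k$ and $p$. By (a), also $\PP(\|g_t\cdots g_1\|>e^{Ct})\le e^{-t}$. We have
\begin{equation}\label{eq:cocycle}
n_{t+s}=e^{-\si_t}n'_se^{\si_t}\,n_t,
\end{equation}
where $n'_s$ is defined from $k_t$ and the steps $g_{t+1},g_{t+2},\dots$. It follows from \eqref{eq:cocycle} with $s=1$, from \eqref{eq:LD} and from (a) that $n_t$ converges to a limit $n_\infty$, with
\begin{equation}\label{eq:tail}
\PP\bigl(\sup_t\|n_t\|>R\bigr)\ll R^{-c},\qquad \PP\bigl(\sup_{s\ge t}\|n_s-n_\infty\|>e^{-ct}\bigr)\ll e^{-ct}.
\end{equation}
The law $\nu_k$ of $n_\infty$ is a Furstenberg measure, read in a chart of the flag variety. For a nonzero polynomial $f$ on $N$,
\begin{equation}\label{eq:nonconc}
\nu_k(|f|\le r\|f\|)\ll r^c.
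\end{equation}
To see this, take a proximal irreducible representation with regular highest weight, and let $\xi$ be the coordinate on its highest weight line. The orbit map $n\mapsto\xi\circ n$ is a closed embedding into an affine hyperplane that misses the origin. So, after passing to a Cartan power, $f(n)=\xi(np)$ with $\|p\|\asymp\|f\|$. For $g=g_t\cdots g_1$ we then have $\limsup_t\|gkp\|/\|g\|\le|f(n_\infty)|$. Now \eqref{eq:nonconc} follows from Guivarc'h's estimate $\PP(\|gp\|\le r\|g\|\|p\|)\ll r^c$, valid for $r\ge e^{-t}$ \cite[\S3.3]{HS}.

\subsection{Avoiding almost invariant vectors}
The following lemma and its proof are a variant of the height function argument of Benoist and Quint \cite{BQ12}.

\begin{lemma}[Non-divergence]\label{lm:nondiv}
For each module $W$ there is $\gamma>0$ with the following property. Let $\Delta<W$ be a discrete subgroup such that $\max(\|[\Delta']^H\|,e^{\gamma n}\|[\Delta']^\perp\|)\ge1$ for every nonzero $\Delta'<\Delta$. Then the $\mu^{*n}$-probability that $g\Delta$ has a nonzero vector of norm at most $r$ is $O(r^\gamma)$.
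\end{lemma}
\begin{proof}
Put $L_s(\Delta')=\max_\chi(\log\|[\Delta']^{(\chi)}\|+s\chi(\la))$, and $L_s(\{0\})=0$. For $s\ge0$, this is $\log\max_k\|e^{s\la}k[\Delta']\|+O(1)$ by \eqref{eq:top}. Two such maxima are attained up to a constant at the same $k$, by compactness, since a product of nonzero analytic functions on $K$ is nonzero. The submodularity of covolumes therefore gives
\[
L_s(\Delta'\cap\Delta'')+L_s(\Delta'+\Delta'')\le L_s(\Delta')+L_s(\Delta'')+C.
\]
Choose constants $n_0,B,\Theta$, each large in terms of the previous ones, and let $\theta_i=\Theta i(2\dim W-i)$. For $\Delta'$ of rank $i\ge1$, set $s(\Delta')=\sup\{s\in\R:L_s(\Delta')<-\theta_i\}$. Let $F(\Delta)=\max(0,\sup s(\Delta'))$. By assumption, $F(\Delta)\le C(\gamma n+1)$.

A primitive subgroup with $s(\Delta')>F(\Delta)-B$ has $L_{F(\Delta)}(\Delta')\le-\theta_i+CB$, while every subgroup of rank $j$ has $L_{F(\Delta)}\ge-\theta_j$. By submodularity and the concavity of $\theta$, there is at most one such primitive subgroup of each rank. For every subgroup, $s(g\Delta')\le s(\Delta')+C\log(2\|g\|)$. Let $g$ have law $\mu^{*n_0}$, and apply \eqref{eq:LD} to the exceptional subgroups. With probability $1-O(e^{-cn_0})$ we get $F(g\Delta)\le\max(0,F(\Delta)-n_0/2)$. By Cauchy--Schwarz and (a), there is $\gamma_1>0$ such that, for $n_0$ large,
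\[
\EE\, e^{\gamma_1F(g\Delta)}\le\tfrac12e^{\gamma_1F(\Delta)}+1.
\]
This holds whenever $F(\Delta)$ is finite. Iterating, $\int e^{\gamma_1F(g\Delta)}d\mu^{*n}\ll1$ if $\gamma$ is small. Finally, a vector of norm at most $r$ forces $F\ge c\log(1/r)-C$.
\end{proof}

Say that $x$ is \emph{$R$-Diophantine for $(W,H)$} if every nonzero $p\in W_x$ satisfies $\|p\|\ge R$ or $\|p^\perp\|\ge R^{-D}$. For a unit vector $w\in\g$, define \emph{$R$-Diophantine for $(W,w)$} in the same way, with $\|wp\|$ in place of $\|p^\perp\|$.

\begin{lemma}[Avoidance]\label{lm:avoid}
Let $W$ be one of our modules and let $R$ be large.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $\max(\|p^H\|,e^{\gamma n}\|p^\perp\|)\ge R^D$ for all nonzero $p\in W^\wedge_x$. Then $gx$ is $R$-Diophantine for $(W,H)$ with $\mu^{*n}$-probability $1-O(R^{-c})$.
\item Let $w$ be a unit nilpotent element. Suppose that $\max_{0\le s\le T}\|e^{sw}p\|\ge R^D$ for all nonzero $p\in W^\wedge_x$. Then $e^{sw}x$ is $R$-Diophantine for $(W,w)$ for a proportion $1-O(R^{-c})$ of $s\in[0,T]$.
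\item There are integers $D_1,D_2$ such that, if $x$ is $R^D$-Diophantine for $(W^\wedge,H)$, $w\in\g\setminus\{0\}$ and $n=\lceil D_1\log R\rceil$, then with $\mu^{*n}$-probability $1-O(R^{-c})$, every nonzero $p\in W_{gx}$ satisfies
\[
\|p\|\ge R\quad\text{or}\quad\|(\Ad(g)w)p\|\ge R^{-D_2}\|\Ad(g)w\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The map $\tau p=R^{-2}p^H+R^{D-1}p^\perp$ commutes with $H$. We apply Lemma~\ref{lm:nondiv} to $\tau W_x$, with $r=2/R$. If $[\Delta']$ is not $G$-invariant, the hypothesis of that lemma holds because $\tau$ contracts exterior powers by at most $R^{2\dim W}$. If it is, then $H$ acts nontrivially on the span of $\Delta'$ by \eqref{eq:faithful}, so $\tau$ multiplies $[\Delta']$ by at least $R$.

(ii) Use the Euclidean norm $\|p\|_*^2=R^{-4}\|p\|^2+R^{2D-2}\|wp\|^2$. The same two cases show that the covolume of each $e^{sw}\Delta'$ for this norm is at least $1$ for some $s\in[0,T]$. Its square is a polynomial in $s$. By the non-divergence theorem of Kleinbock and Margulis \cite[Theorem~5.2]{KM98}, the lattice $e^{sw}W_x$ then has a nonzero vector with $\|p\|_*\le2/R$ only for a proportion $O(R^{-c})$ of $s$.

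(iii) Let $\|w\|=1$. Take $D_1$ so large that $\max(\|p^H\|,e^{\gamma n}\|p^\perp\|)\ge R^D/2$ on $W_x^\wedge\setminus\{0\}$. We may assume $\|g\|\le R^C$. If $p$ violates the conclusion, then $p_0=g^{-1}p\in W_x$ satisfies $\|p_0\|\le R^C$ and $\|wp_0\|\le R^{C-D_2}$. Let $\Delta$ be generated by all vectors of $W_x$ with these two properties. By Lemma~\ref{lm:thick}, nonzero exterior products of vectors of $W_x$ have norm at least $R^{-C}$. So by Cramer's rule, $w$ has norm at most $R^{C-D_2}$ on the span of $\Delta$. For $D_2$ large, \eqref{eq:faithful} shows that no $[\Delta']$ with $\Delta'<\Delta$ is $G$-invariant. Apply Lemma~\ref{lm:nondiv} to $R^{-2}\Delta$ with $r=1/R$.
\end{proof}

\subsection{The algebra generated by returns}
Both of our closing lemmas rest on the next statement. It combines the stabilization over scales of \cite{LMMSW} with the use of integral determinants in \cite[\S3.4]{HS}. For a subspace $\fs\subset\g$ and $L\in\End\g$, let $\df_\fs(L)$ be the norm of the map $\fs\to\g/\fs$ induced by $L$. Note that $\df_\fs(LL')\le\df_\fs(L)\|L'\|+\|L\|\df_\fs(L')$. Put $m_0=(\dim\g)^2+1$.

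\begin{lemma}\label{lm:algebra}
There is $C_0$ such that the following holds. Let $2\le T_1\le\dots\le T_{m_0}$, and let $x=g\Gamma$ with $\|g\|\le T_1$. For each $i$, let $\Gamma_i\subset g\Gamma g^{-1}$ be a set of elements of norm at most $T_i$. Suppose that $\df_\fs(\ad w)\ge1/T_1$ for some unit $w\in\g$, and that $\df_\fs(\Ad\gamma)\le T_{m_0}^{-C_0}$ for all $\gamma\in\bigcup\Gamma_i$. Then there exist $i<m_0$ and a nonzero $p\in(W_0)_x$ such that $\|p\|\le T_i^{C_0}$ and $\gamma p=\pm p$ for all $\gamma\in\Gamma_{i+1}$.
\end{lemma}
\begin{proof}
Let $\mathcal A_i$ be the unital algebra generated by $\Ad(\Gamma_1\cup\dots\cup\Gamma_i)$. For some $i<m_0$ we have $\mathcal A_i=\mathcal A_{i+1}$. This algebra has a basis $(L_j)$ of words of length at most $m_0$ in the generators of $\mathcal A_i$. The vectors $L_j\Ad g$ lie in $(\End\g)_x$, so their exterior product $\tilde p$ has norm between $T_i^{-C}$ and $T_i^C$. Each $\gamma\in\Gamma_{i+1}$ preserves their span and the lattice, so $\gamma\tilde p=\pm\tilde p$.

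If $\tilde p$ were $G$-invariant, $\mathcal A_i$ would contain $\Ad G$, and hence $\ad w$. By Cramer's rule, $\ad w$ would be a combination of the $L_j$ with coefficients at most $T_i^C$. Then $\df_\fs(\ad w)\le T_{m_0}^{C-C_0}$, which is impossible for $C_0$ large. So the image $p$ of $\tilde p$ in $W_0$ is nonzero.
\end{proof}

\section{Unipotent orbits avoid small sets}\label{sc:unip}

This section does not involve the random walk. It proves the following.

\begin{theorem}\label{thm:unip}
There is a module $W_1=W_0^{\wedge\cdots\wedge}$ with the following property. For every $\eps>0$ there exist $A,c_0>0$ such that, for $\de$ small, if $Z\subset X$ is a Borel set with $m_X(B(\de)Z)\le\de^\eps$, if $w\in\g$ is nilpotent, and if
\[
\max_{0\le s\le1}\|e^{sw}p\|\ge\de^{-A}\quad\text{for all nonzero }p\in(W_1)_x,
\]
then $|\{s\in[0,1]:e^{sw}x\in Z\}|\le\de^{c_0}$.
\end{theorem}

We use \L ojasiewicz's inequality in the following form \cite[\S2.6]{BCR}. If $\cW'\subset\cW$ are compact semialgebraic sets, a locally bounded semialgebraic function on $\cW\setminus\cW'$ grows at most like a power of $1/\dist(\cdot,\cW')$.

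\subsection{A statement suited to induction}
Fix an $\mathfrak{sl}_2$-triple $(\se,\mathsf h,\mathsf f)$ in $\g$. Let $\g_j$ be the eigenspaces of $\ad\mathsf h$; we may take them to be orthogonal. Put $a_t=e^{t\mathsf h}$ and $g^{(t)}=a_{-t}ga_t$. Let $U$ and $P$ be the connected subgroups with Lie algebras $\fu=\bigoplus_{j>0}\g_j$ and $\fp=\bigoplus_{j\le0}\g_j$. The product map $P\times U\to G$ is injective and open.

Let $\fu[0]$ be a small ball in $\fu$ and $\fu[t]=\Ad(a_t)\fu[0]$. For a subalgebra $\fv\subset\fu$, put $V=\exp\fv$, $\fv[t]=\fv\cap\fu[t]$ and $V[t]=\exp\fv[t]$. Then $V[t]V[t]\subset V[t+1]$, and $e^s\fv[t]\subset\fv[t+s]\subset e^{Cs}\fv[t]$ for $s\ge0$. Moreover,
\begin{equation}\label{eq:slow}
\log(v_1v)-\log v\in Ce^{t'-t}\fv[t]\qquad(v_1\in V[t'],\ v\in V[t],\ t'\le t).
\end{equation}
We identify $V$ with $\fv$ when speaking of polynomials or of the Haar measure $|\cdot|$. For a subset $Y$ of a $V$-space, set
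\[
\sd_t(Y,x)=\frac{|\{v\in V[t]:vx\in Y\}|}{|V[t]|},\qquad \sd_t(Y)=\sd^V_t(Y)=\sup_x\sd_t(Y,x).
\]

\begin{lemma}\label{lm:density}
If $\sd_t(Y,y)\le\beta$ for all $y\in Y$, then $\sd_{t'}(Y)\ll\beta$ for all $t'\ge t$. Consequently, if $\sd_t(Y,x)\ge\beta$ and $t_1,\dots,t_J\le t$, the set $Y^\flat$ of those $y\in Y$ with $\sd_{t_i}(Y,y)\ge c\beta/J$ for all $i$ satisfies $\sd_t(Y^\flat,x)\ge\beta/2$.
\end{lemma}
\begin{proof}
If $v_0\in V[t-1]$ and $v_0x\in Y$, then $V[t-1]\subset V[t]v_0$. Hence $\sd_{t-1}(Y,x)\ll\beta$ for all $x$. Average this bound over the points $vx$, $v\in V[t'+1]$. For the second claim, apply the first to the set of $y\in Y$ that fail the $i$-th condition.
\end{proof}

Fix $\eps>0$ and let $\ell=\log(1/\de)$. For an integer $A\ge1$, call $Z$ \emph{$A$-admissible} if $m_X(B(A\de)Z)\le\de^\eps$ and, for all $z\in Z$ and all integers $0\le i\le A$, $1\le j\le A$, every nonzero $p\in a_{-i\ell}(W_0)_z$ satisfies
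\begin{equation}\label{eq:adm}
\|p\|\ge A\de^{-j}\quad\text{or}\quad\|\se p\|\ge A\de^{2Dj}.
\end{equation}
Lemma~\ref{lm:thick} then applies to the points $a_{-i\ell}z$, with $r=\de^C$. Admissibility gets stronger as $A$ grows. If $A'\ge CA$ and $Z$ is $A'$-admissible, then $B(\de^{A'})Z$ is $A$-admissible.

\begin{proposition}\label{pr:ind}
Let $\cW$ be a compact semialgebraic family of $k$-dimensional subalgebras of $\fu$ containing $\se$. There exist $A,c_0>0$ such that, for $\de$ small, $\sd^V_{A\ell}(Z)\le\de^{c_0}$ for every $\fv\in\cW$ and every $A$-admissible $Z$.
\end{proposition}

By Lemma~\ref{lm:density}, the conclusion persists if $A$ is increased and $c_0$ decreased.

\begin{proof}[Deduction of Theorem~\ref{thm:unip}]
The hypothesis, applied to a shortest vector of $(W_1)_x$, gives $\|w\|\ge\de^{-A/C}$. Suppose first that $w$ is a positive multiple of a fixed $\se$, which we complete to a triple by the Jacobson--Morozov theorem. Apply Proposition~\ref{pr:ind} to $\fv=\R\se$, with $(\de^2,\eps/2)$ in place of $(\de,\eps)$. It bounds the time spent at points of $Z$ that satisfy \eqref{eq:adm}. Lemma~\ref{lm:avoid}(ii), applied to the translates of the orbit by $a_{-i\ell}$, bounds the time spent at other points. This proves the theorem for such $w$, with the module $W_0^\wedge$.

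For uniformity in $w$, we argue by induction over the finitely many nilpotent orbits $\mathcal O$. Suppose that the theorem holds on the boundary $\partial\mathcal O$ with a module $W'$, and let $A'$ be its exponent for $\eps/2$. Write $w=Tu$ with $u\in\mathcal O$ a unit vector. Let $A''$ be large in terms of $A'$.

If $u$ is $\de^{A''}$-far from the unit vectors of $\partial\mathcal O$, then $u=\Ad(g)\se$ for a fixed $\se\in\mathcal O$, with $\|g\|\le\de^{-CA''}$. Apply the first case to $g^{-1}Z$ and $g^{-1}x$, at the scale $\de^{CA''}$.

Otherwise $\|u-u'\|\le\de^{A''}$ for some $u'\in\partial\mathcal O$. Let $R=\de^{-A'-1}$. By Lemma~\ref{lm:avoid}(ii), all but a proportion $O(R^{-c})$ of the points $y$ of our orbit are $R$-Diophantine for $(W',u)$. For such $y$, Markov's inequality gives $\max_{0\le s\le R^{D+1}}\|e^{su}p\|\gg R$ for all nonzero $p\in W'_y$. In this range of $s$ we have $e^{su'}e^{-su}\in B(\de/2)$. So the induction hypothesis, applied to $u'$ and $B(\de/2)Z$, bounds the time spent in $Z$ by the segment of length $R^{D+1}$ starting at $y$. Averaging over $y$ proves the theorem on $\mathcal O$, with the module $W'^\wedge$.
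\end{proof}

\subsection{Setting up the induction}
We prove Proposition~\ref{pr:ind} by downward induction on $k$ and, for fixed $k$, by induction on $\dim\cW$.

Suppose that $V=U$. Let $t=A\ell$, $z\in Z$, and let $\mathcal B$ be the product of a ball of radius $\de/3$ in $P$ with $U[0]$. Then $a_t\mathcal Ba_{-t}\subset B(\de/3)U[t]$. The image of the normalized Haar measure of $\mathcal B$ under $g\mapsto ga_{-t}z$ is bounded by a density of integral $O(1)$ and Lipschitz norm at most $\de^{-C}$. Pair its $a_t$-translate with a Lipschitz function equal to $1$ on $B(\de/3)Z$ and supported in $B(\de)Z$. By \eqref{eq:mix}, $\sd_t(Z,z)\ll\de^\eps+\de^{cA-C}$, and Lemma~\ref{lm:density} concludes.

From now on $V\ne U$. Let $\fv_\infty=\lim_{t\to\infty}\Ad(a_{-t})\fv$. This is the graded subalgebra spanned by the lowest weight components of elements of $\fv$, and it contains $\se$. Let $\fc\ne0$ be its orthogonal complement in $\fu$. Then $\fv$ is the graph of a linear map $\Lambda\colon\fv_\infty\to\fc$ which strictly raises weights. So $\Ad(a_{-t})\fv$ is the graph of a map of norm $O(e^{-t}\|\Lambda\|)$. If $\vartheta$ is the trace of $\ad\mathsf h$ on $\fv_\infty$, the Pl\"ucker vector of $\fv$ has weights at least $\vartheta$, whence
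\begin{equation}\label{eq:vol}
|V[t]|\gg e^{\vartheta t}\qquad(t\ge0).
\end{equation}
Let $\fm$ be the normalizer of $\fv$ in $\fu$, and set
\[
\fs=\{w\in\g:\Ad(V_\infty)w\subset\fp\oplus\fv_\infty\}.
\]
The space $\fs$ is graded, $V_\infty$-invariant and equal to $(\fs\cap\fp)\oplus\fv_\infty$. It is a subalgebra, since $[\fs,\fs]$ is $V_\infty$-invariant and contained in $\fp+\fs$. The map $(\ad\se)^j$ injects $\fs\cap\g_{-j}$ into $\fs\cap\g_j$, so
\begin{equation}\label{eq:jac}
\sum_{j>0}j\dim(\fs\cap\g_{-j})\le\vartheta.
\end{equation}

Let $\Theta=\Theta(\fv)$ be the least number, at least $2+\|\Lambda\|$, such that
\begin{equation}\label{eq:Theta}
\dist(w,\fs)\le\Theta\max_{v\in V_\infty[-1]}\dist(\Ad(v)w,\fp\oplus\fv_\infty),\qquad
\dist(u,\fm)\le\Theta\df_\fv(\ad u)
\end{equation}
for all $w\in\g$ and $u\in\fu$. It is a finite semialgebraic function on $\cW$. It is thus continuous outside a compact semialgebraic subset $\cW'$ of smaller dimension.

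Let $A_0$ and $c_0\le1$ be constants given by the induction hypothesis, both for $\cW'$ and for the family of all subalgebras of dimension $k+1$ containing $\se$. Let $A_1=CA_0$, and let $Z$ be $A$-admissible with $A$ large. Then $Z^+=B(\de^{A_1})Z$ is $A_0$-admissible. If $\fv$ is within $\de^{CA_1}$ of some $\fv_1\in\cW'$, a linear isometry $\fv\to\fv_1$ close to the identity gives $\sd^V_{A_0\ell-1}(Z)\ll\sd^{V_1}_{A_0\ell}(Z^+)\le\de^{c_0}$. We may therefore assume that $\Theta\le\de^{-A_2}$ for some fixed $A_2$.

The hypothesis in dimension $k+1$ is used through the following lemma.

\begin{lemma}\label{lm:poly}
There is $b_0$, depending on $A_0$, such that the following holds. Let $Q$ be a polynomial map from the unit ball of $\R^k$ to $\fm$, with $\|Q(0)\|\le1$ and $\max\dist(Q,\fv)\ge\de^{-b_0}$. Let $t\ge C\log\max\|Q\|$ and $x\in X$. Then the proportion of pairs $(\xi,v)$, with $v\in V[t]$, such that $e^{Q(\xi)}vx\in B(\de^{A_1}/2)Z$ is $O(\de^{c_0})$.
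\end{lemma}
\begin{proof}
Let $q$ be the image of $e^Q$ in the group $\exp(\fm)/V$. Among the polynomials $(\partial_iq)q^{-1}$, say that $\omega=(\partial_1q)q^{-1}$ has the largest supremum $M$. Integrating in this nilpotent group gives $M\ge\de^{-b_0/C}$. By the Remez inequality, $\|\omega(\xi)\|\ge\de^CM$ outside a proportion $\de$ of $\xi$. Fix such a $\xi$. Let $\theta=\de^{-CA_0}/M$, and let $w\in\fm\cap\fv^\perp$ represent $\theta\omega(\xi)$. We may arrange that $\|w\|$ exceeds the radius of $\fu[A_0\ell]$.

For $|s|\le1$ put $\xi_s=\xi+(s\theta,0,\dots,0)$. Then $\theta\omega(\xi_s)=w+O(\theta^2M)$. If $b_0$ is large, integration gives
\[
e^{Q(\xi_s)}\in B(\de^{A_1}/2)\,e^{sw}v_se^{Q(\xi)}\qquad\text{with }v_s\in V[t].
\]
The map $v\mapsto v'=v_se^{Q(\xi)}ve^{-Q(\xi)}$ preserves measure and sends $V[t]$ into $V[t+3]$. So it suffices to bound the proportion of $(s,v')\in[-1,1]\times V[t+3]$ with $e^{sw}v'e^{Q(\xi)}x\in Z^+$.

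The elements $e^{sw}v'$ form a subset $F$ of the group $V'=\exp(\R w+\fv)$, and $|V'[A_0\ell]F|\ll|F|$. Average the bound $\sd^{V'}_{A_0\ell}(Z^+)\le\de^{c_0}$ over $V'[A_0\ell]F$. Then average over $\xi$, using $\theta\le\de$.
\end{proof}

\subsection{Parallel orbits}
Let $r$ be a large parameter and $\eta=\de^r$. For $\tau\ge r\ell$, define
\[
\sB_\tau=\{g\in B(\eta):g^{(\tau)}\in B(\eta)\},\qquad \sC_\tau=\{g\in\sB_\tau:V[\tau]g\subset P\,U[0]\,V\}.
\]
The symbol $\star$ denotes an exponent that may depend on $A_2$ and $b_0$, but not on $r$. We write $g\approx g'$ if $g'g^{-1}\in B(\de^{r-\star})$.

\begin{lemma}[Shearing]\label{lm:shear}
Let $g\in\sC_\tau$ and $\tau'=\tau+(b_0+2)\ell$.
\begin{enumerate}[label=(\roman*)]
\item We have $g^{(\tau)}=e^we^s$ with $s\in\fs$, $\|s\|\ll\eta$ and $\|w\|\le\Theta^Ce^{-\tau}$.
\item There are a polynomial map $Q\colon V\to\fm$ and a map $\phi\colon V[\tau']\to V$ such that $vg\approx e^{Q(v)}\phi(v)$ and $\|Q(v)\|\le\de^{-\star}$ on $V[\tau']$, and $e^{Q(1)}\approx1$. After conjugation by $a_{-\tau'}$, the map $\phi$ is $\de^{r-\star}$-close to the identity in the $C^1$ norm.
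\end{enumerate}
\end{lemma}
\begin{proof}
The map $(u,v)\mapsto e^uv$ from $\fc\times V$ to $U$ is unipotent triangular with respect to the weights. So it has a polynomial inverse, with coefficients at most $\Theta^C$. For $v\in V[\tau'+1]$, the element $(vgv^{-1})^{(\tau')}$ lies in $B(\de^{r-\star})$. Decompose it along $PU$ and conjugate back. This gives a unique decomposition
\[
vg=p(v)e^{u(v)}\phi(v),\qquad p(v)\in P,\quad u(v)\in\fc,\quad\phi(v)\in V.
\]
Here $p(v)\approx1$, $e^{u(1)}\approx1$, and $\phi$ is as in (ii). Since $g\in\sC_\tau$, we have $\|u\|\le\Theta^C$ on $V[\tau]$.

(i) Write $g^{(\tau)}=e^we^s$ with $w\perp\fs$ and $s\in\fs$, both of norm $O(\eta)$. Conjugate the decomposition by $a_{-\tau}$, and replace $\Ad(a_{-\tau})\fv$ by $\fv_\infty$. We see that, for $v\in V_\infty[-1]$, the element $vg^{(\tau)}v^{-1}$ is within $\Theta^Ce^{-\tau}$ of the germ of $PV_\infty$ at $1$. This germ is tangent to $\fp\oplus\fv_\infty$. It is stable under right multiplication by small elements of $\exp\fs$, since $\fs=(\fs\cap\fp)\oplus\fv_\infty$ is a subalgebra. As $\Ad(v)s\in\fs$, we obtain
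\[
\dist(\Ad(v)w,\fp\oplus\fv_\infty)\ll\Theta^Ce^{-\tau}+\|w\|^2.
\]
Now use \eqref{eq:Theta} and the smallness of $\Theta\eta$.

(ii) The decomposition along $PU$ is a block triangular factorization of matrices. Hence $u=Q_1/f$, where $Q_1$ is a polynomial map and $f=1+O(\de^{r-\star})$ is a product of principal minors of $(vgv^{-1})^{(\tau')}$. Since $\|Q_1\|\le2\Theta^C$ on $V[\tau]$, we have $\|Q_1\|\le\de^{-\star}$ on $V[\tau'+1]$. Thus $vg\approx e^{Q_1(v)}\phi(v)$ on that set.

Let $v\in V[\tau']$, $v_1\in V[0]$ and $q=e^{Q_1(v)}$. By \eqref{eq:slow}, $e^{Q_1(v_1v)}\approx q$. Therefore $v_1q\phi(v)\approx v_1vg\approx q\phi(v_1v)$, and $q^{-1}v_1q\in B(\de^{r-\star})V$. So $\df_\fv(\Ad q^{-1})\le\de^{r-\star}$. The same bound holds for $\ad Q_1(v)$, which is a polynomial in $\Ad q^{-1}$. By \eqref{eq:Theta}, we can take for $Q$ the orthogonal projection of $Q_1$ to $\fm$.
\end{proof}

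\begin{lemma}[Closing lemma]\label{lm:closeU}
There is $\kappa>0$, independent of $r$, such that if $\si$ is a large enough multiple of $\ell$ and $A\ge\si/\ell$, then $\sd_{2\si}(Z\cap\sC_\si y)\le e^{-(\vartheta+\kappa)\si}$ for all $y\in X$.
\end{lemma}
\begin{proof}
Let $\theta$ be a small constant, $\kappa=\theta^{m_0}$ and $t_i=\theta^{m_0+1-i}\si$. We may assume $\Theta,\de^{-C}\le e^{t_1}$. Let $F=Z\cap\sC_\si y$ and suppose that the bound fails. Lemma~\ref{lm:density} gives $z\in F$ such that, for each $i\le m_0$, the set $E_i=\{v\in V[\si+t_i]:vz\in F\}$ has density $\gg e^{-\vartheta\si-t_1}$ in $V[\si+t_i]$.

For $v\in E_i$, write $vz=bz$ with $b\in\sC_\si\sC_\si^{-1}$. The element $\gamma_v=(b^{-1}v)^{(\si)}$ fixes $x=a_{-\si}z$ and has norm at most $e^{Ct_i}$. By Lemma~\ref{lm:shear}(i), and since $\Ad(a_{-\si})\fv$ is close to $\fv_\infty$, we have $\df_\fs(\Ad\gamma_v)\le e^{Ct_i-\si}$. Also, $\fs$ is far from being an ideal: for a unit $u\in\fc\cap\g_j$, the map $\ad u\circ\ad\mathsf f$ sends $\se\in\fs$ to $ju\perp\fs$. So Lemma~\ref{lm:algebra} gives $i$ and a nonzero $p\in(W_0)_x$ such that $\|p\|\le e^{Ct_i}$ and
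\begin{equation}\label{eq:bdd}
\|v^{(\si)}p\|\le e^{Ct_i}
\end{equation}
for $v\in E_{i+1}$. The same bound follows on $V[\si_1]E_{i+1}$, where $\si_1=\si-C\ell$.

Suppose that $v,v'\in E_{i+1}$ and $v'v^{-1}\in V[\si_1+1]$. Then $v'v^{-1}$ and an element of $\sB_\si\sB_\si^{-1}$ send $vz$ to the same point. By Lemma~\ref{lm:thick} at $a_{-\si}vz$ they are equal, so $v'v^{-1}\in V[0]$. Hence $|V[\si_1]E_{i+1}|\gg|V[\si_1]||E_{i+1}|$. By \eqref{eq:vol}, this product set has density at least $e^{-Ct_1}$ in $V[\si+t_{i+1}+1]$. The Remez inequality extends \eqref{eq:bdd} to all of $V[\si+t_{i+1}]$. Restricting to $\exp(\R\se)$, we find $\|\se p\|\le e^{Ct_i-2t_{i+1}}$. For $\theta$ small, this contradicts \eqref{eq:adm} with $j=\lceil Ct_i/\ell\rceil$.
\end{proof}

\begin{lemma}[A sheared pair]\label{lm:pairU}
For every large $r$ there is $r'$ such that the following holds if $A\ge r'$. Let $Y\subset Z$ with $\sd_{r'\ell}(Y)\ge\beta\ge\de^{\kappa/10}$. Then there exist $\tau'\ge r\ell$, $y\in X$ and a polynomial map $Q\colon V\to\fm$ with
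\[
\|Q(1)\|\le1,\qquad \de^{-b_0}\le\max_{V[\tau']}\dist(Q,\fv),\qquad\max_{V[\tau']}\|Q\|\le\de^{-\star},
\]
such that $\{v\in V[\tau']:vy\in Y,\ e^{Q(v)}vy\in B(\de^{r-\star})Y\}$ has density $\gg\beta^2$.
\end{lemma}
\begin{proof}
We take $r$ and $b_0$ to be integers. Let $\tau_0=2r\ell$, let $\si$ be a large multiple of $\tau_0$, and put $r'=2\si/\ell$. Let $Y^\flat$ be given by Lemma~\ref{lm:density} for all the scales $j\ell\le2\si$. Let $n(\tau)$ be the least number of sets $\sC_\tau y$ covering $Y^\flat$. Since $\sC_{\tau_0}\supset B(e^{-C\tau_0})$, we have $n(\tau_0)\le e^{C\tau_0}$. By Lemma~\ref{lm:closeU}, $n(\si)\gg\beta e^{(\vartheta+\kappa)\si}$. Hence $n(\tau+\ell)\ge\de^{-\vartheta-\kappa/2}n(\tau)$ for some multiple $\tau\in[\tau_0,\si)$ of $\ell$. So some set $Y^\flat\cap\sC_\tau y_0$ cannot be covered by fewer than $\de^{-\vartheta-\kappa/2}$ sets $\sC_{\tau+\ell}y$.

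By Lemma~\ref{lm:shear}(i) and \eqref{eq:jac}, the set $a_{-\tau-\ell}\sC_\tau a_{\tau+\ell}$ is covered by $O(\de^{-\vartheta})$ balls of radius $\eta/2$. So $\sC_\tau$ splits into $O(\de^{-\vartheta})$ pieces, within each of which $g'g^{-1}\in\sB_{\tau+\ell}$. Choosing greedily in one piece, we find $g_1,\dots,g_M\in\sC_\tau$, with $M\gg\de^{-\kappa/2}$ and $y_j=g_jy_0\in Y^\flat$, such that
\begin{equation}\label{eq:sep}
V[\tau+\ell]\,g_jg_i^{-1}\not\subset P\,U[0]\,V\qquad(i<j).
\end{equation}
Let $\tau'$, $Q_j$, $\phi_j$ be given by Lemma~\ref{lm:shear}(ii). The sets $\phi_j(\{v\in V[\tau']:vy_j\in Y\})$ have density $\gg\beta$ in $V[\tau'+1]$. By Cauchy--Schwarz, two of them, with indices $i<j$, overlap in density $\gg\beta^2$. Put $y=y_j$ and $e^Q=e^{Q_i}e^{-Q_j}$.

If $\phi_j(v)=\phi_i(v')$, then $v$ and $v'$ are $\de^{r-\star}$-close after conjugation by $a_{-\tau'}$. Hence $e^{Q_i(v)}\approx e^{Q_i(v')}$, and $e^{Q(v)}vg_j\approx v'g_i$. This gives the density statement. Such a $v'$ exists for every $v\in V[\tau+\ell]$, so \eqref{eq:sep} forces $\max_{V[\tau+\ell]}\dist(Q,\fv)\gg1$. Since $Q$ is a polynomial and $e^{Q(1)}\approx1$, the maximum over $V[\tau']$ is $\gg\de^{-b_0-1}$.
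\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:ind}}
Let $\rho=\de^{\star}$ be so small that $e^{Q(v)}B(\rho)e^{-Q(v)}\subset B(\de^{A_1}/4)$ for all $Q$ and $v\in V[\tau']$ as in Lemma~\ref{lm:pairU}. It is essential that $\rho$ does not depend on $r$. Partition $Z$ into at most $\rho^{-C}$ cells of diameter less than $\rho$, and let $\cN(Y)$ be the number of cells meeting $Y$.

We claim that if $Y$ is as in Lemma~\ref{lm:pairU}, and also $\beta\ge\de^{c_0/10}$, then some $Y'\subset Y$ satisfies
\begin{equation}\label{eq:decU}
\cN(Y')\le\de^{c_0/4}\cN(Y)\quad\text{and}\quad\sd_{r\ell/2}(Y')\gg\beta^2.
\end{equation}
Call $z$ \emph{bad} if $e^{Q(v)}z\in B(\de^{A_1}/2)Z$ for a proportion at least $\de^{c_0/2}$ of $v\in V[\tau']$. By Lemma~\ref{lm:poly}, the set of bad points has $\sd_{\tau'}\ll\de^{c_0/2}$. So the set $E$ of those $v$ in the conclusion of Lemma~\ref{lm:pairU} for which $vy$ is not bad still has density $\gg\beta^2$. For $v_0\in V[\tau']$ define
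\[
Y_{v_0}=\{z\in Y\text{ not bad}:e^{Q(v_0)}z\in B(\de^{A_1}/4)Z\}.
\]
A given cell meets $Y_{v_0}$ for a proportion at most $\de^{c_0/2}$ of $v_0$. So $Y_{v_0}$ satisfies the first condition in \eqref{eq:decU} outside a proportion $\de^{c_0/4}$ of $v_0$.

Next apply Lemma~\ref{lm:density} to $V$ acting on itself. For a proportion $\gg\beta^2$ of $v_0$, the set $E$ has density $\gg\beta^2$ in $V[r\ell/2]v_0$. On this box $Q$ varies by at most $\de^{r/2-\star}$, by \eqref{eq:slow}. So $vy\in Y_{v_0}$ for all $v\in E\cap V[r\ell/2]v_0$, which gives the second condition. Some $v_0$ satisfies both, and the claim follows.

Choose $J$ with $\de^{Jc_0/4}\rho^{-C}<1$. Choose the $J$ successive values of $r$, starting from the last one, and then $A$. Let $c_1=3^{-J}\min(c_0,\kappa)/10$. If $\sd_{A\ell}(Z)>\de^{c_1}$, then $J$ applications of the claim produce a nonempty set meeting no cell. This proves the proposition.\qed

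\section{Convolution powers of the Furstenberg measure}\label{sc:conv}

We return to the notation of Section~\ref{sc:dioph}. Convolutions are taken in the group $N$, whose Haar measure is $|\cdot|$, and $\check\nu$ is the image of $\nu$ under inversion.

\begin{proposition}\label{pr:conv}
For every $\eps_0\in(0,1)$ there exist an integer $q$ and $c_2>0$ such that the following holds for $\rho$ small and $k\in K$. Up to a measure of mass $\rho^{c_2}$, the measure $\nu_k$ is a positive combination of probability measures $\nu$, supported in $N(\rho^{-\eps_0})$, with the following property. If $S\subset N$ satisfies $|N(1)n\cap N(\rho)S|\le\rho^{\eps_0}$ for all $n\in N$, then $(\nu*\check\nu)^{*q}(S)\le\rho^{c_2}$.
\end{proposition}

\subsection{The abelian quotient}
Write $\bar n$ for the image of $n$ in $N/[N,N]=\R^m$.

\begin{lemma}\label{lm:abelian}
For every small $\eps>0$ there exist $q$ and $c'>0$ such that, up to a measure of mass $\rho^{c'}$, the measure $\nu_k$ is a positive combination of probability measures $\nu$ on $N(\rho^{-\eps})$ with the following property. If $S$ is the sum of $q$ independent vectors with law $\bar\nu$, there is an event $\mathcal G$ of probability at least $1-\rho^{c'}$ such that
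\[
\PP(\mathcal G,\ \|S-x\|\le\rho^2)\le\rho^{2m-C\eps}\qquad(x\in\R^m).
\]
\end{lemma}
\begin{proof}
Let $L$ be large in terms of $\eps$, and let $J=\lceil C\log(1/\rho)/L\rceil$. For $0\le j<J$ put
\[
I_j=\Ad(e^{\si_{jL}})(\bar n_{(j+1)L}-\bar n_{jL}),\qquad u_j=\bigl\lceil\log^+\|I_j\|+\|\si_{(j+1)L}-\si_{jL}-L\la\|\bigr\rceil.
\]
Given the first $jL$ steps, $I_j$ has the law of $\bar n_L$ for the starting point $k_{jL}$.

\smallskip\noindent\underline{Step 1:} Fix the scales.\\
By \eqref{eq:LD}, \eqref{eq:tail}, (a) and H\"older's inequality, there is $\gamma>0$ such that the conditional expectation of $e^{\gamma u_j}$ is at most $e^{\gamma\eps^2L/2}$. So $\sum u_j\le\eps^2LJ$ with probability at least $1-e^{-J}$. We discard the complementary event. We also discard the events $n_\infty\notin N(\rho^{-\eps})$ and $\|\bar n_\infty-\bar n_{JL}\|>\rho^3$. It is then enough to treat $\xi=\bar n_{JL}$ in place of $\bar n_\infty$.

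Partition the remaining paths according to the values of the $u_j$ and of the integer parts $\si^j$ of the $\si_{jL}$, in some basis of $\fa$. There are at most $L^{CJ}$ classes. After discarding a total probability $e^{-J}$, the conditional law $\PP'$ on each class satisfies $\PP'\le L^{CJ}\PP$. The measures $\nu$ are the laws of $n_\infty$ under the $\PP'$. Fix one class and let $T_j=\Ad(e^{\si^j})$. Then $\|T_J^{-1}\|\le\rho^2$.

Call $j$ \emph{regular} if $u_j+\dots+u_i\le\eps L(i-j+1)$ for all $i\ge j$. By the maximal inequality, at most $\eps J$ indices are not regular. For regular $j$ and $j\le i\le J$, we have $\PP'$-almost surely
\begin{equation}\label{eq:reg}
\|T_j(\xi-\bar n_{iL})\|\ll e^{\eps L-cL(i-j)},\qquad\|T_jT_J^{-1}\|\ll1.
\end{equation}
In this proof the implied constants do not depend on $L$.

\smallskip\noindent\underline{Step 2:} Most increments are non-degenerate.\\
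Say that a path is \emph{flat} at $j$ if, under $\PP'$ and given its first $jL$ steps, $I_j$ lies within $e^{-\eps L}$ of some affine hyperplane with probability at least $1/2$. Let $\mathcal F_j$ be the event that the path is flat at $j$ and $I_j$ falls in this slab. Under $\PP$, its conditional probability is $O(e^{-c\eps L})$, by \eqref{eq:nonconc} and \eqref{eq:tail}. So the $\PP'$-probability that $\eps J/4$ of the $\mathcal F_j$ occur is at most $L^{CJ}2^Je^{-c\eps^2LJ}\le e^{-J}$. By Azuma's inequality under $\PP'$, a path is then flat at fewer than $\eps J$ indices, except with probability $O(e^{-c\eps^2J})$.

\smallskip\noindent\underline{Step 3:} Add independent copies.\\
Take $q=\lceil e^{CL}\rceil$ independent paths with law $\PP'$. Let $S$ be the sum of their vectors $\xi$, and let $M_j$ be its conditional expectation given the first $jL$ steps of all paths. Let $j$ be regular. By \eqref{eq:reg}, $\|T_j(S-M_{j+j_0})\|\le1$ for a constant $j_0$. By Chebyshev's inequality, the bound $\|T_j(M_{j+j_0}-M_j)\|\le\sqrt qe^{2\eps L}$ fails with conditional probability at most $e^{-\eps L}$. Considering residue classes modulo $j_0$, we see that it fails for fewer than $\eps J$ indices, except with probability $e^{-J}$. Let $\mathcal G$ be the event that this holds and that every path is flat at fewer than $\eps J$ indices.

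Suppose that $j$ is regular and that at least half of the paths are not flat at $j$. Conditionally, $T_jM_{j+1}$ is a sum of $q$ independent vectors, each ranging over a set of diameter $O(e^{\eps L})$. By \eqref{eq:reg}, half of them have variance $\gg e^{-2\eps L}$ in every direction. Its characteristic function at frequencies $\|\zeta\|\le ce^{-\eps L}$ is thus at most $\exp(-cqe^{-2\eps L}\|\zeta\|^2)$ in modulus. By Esseen's inequality, it falls in a given ball of radius $e^{\eps L}$ with probability at most $e^{C\eps L}q^{-m/2}$. Let $\vartheta$ be the trace of $\ad\la$ on $\R^m$. Covering an ellipsoid by such balls, we find that the event
\begin{equation}\label{eq:track}
\|T_{j+1}(M_{j+1}-x)\|\le2\sqrt qe^{2\eps L}
\end{equation}
has conditional probability at most $e^{(C\eps-\vartheta)L}$.

If $\mathcal G$ holds and $\|T_J(S-x)\|\le1$, there are at least $(1-C\eps)J$ indices $j$ which satisfy both \eqref{eq:track} and the assumptions of the last paragraph. Summing over the possible sets of indices gives
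\[
\PP(\mathcal G,\ \|T_J(S-x)\|\le1)\le2^Je^{(C\eps-\vartheta)LJ}\le\rho^{-C\eps}/\det T_J.
\]
A ball of radius $\rho^2$ is covered by $O(\rho^{2m}\det T_J)$ such ellipsoids.
\end{proof}

\subsection{Lifting to the nilpotent group}

\begin{lemma}\label{lm:nil}
There is $q_0$ such that the following holds for $R\ge2$. Let $\psi$ be a measure of mass at most $1$ on $N(R)$, whose projection to $N/[N,N]$ has a density of $L^2$-norm at most $R$. Then $\psi^{*q_0}$ has a density of $L^2$-norm at most $R^C$.
\end{lemma}
\begin{proof}
We use induction on the nilpotency class, for all simply connected nilpotent groups. Let $N'\subset[N,N]$ be the last nontrivial term of the lower central series. Replacing $\psi$ and $R$ by powers, we may assume that the projection of $\psi$ to $N/N'$ has $L^2$-norm at most $R$.

For a character $\zeta$ of $N'$, let $\pi_\zeta$ be the induced representation of $N$. There are unit vectors $u,u'\in\fn$ with $[u,u']\in\mathrm{Lie}(N')$ and $|\zeta([u,u'])|\gg\|\zeta\|$. They generate a Heisenberg algebra, on which $\pi_\zeta$ is a multiple of a Schr\"odinger representation. So for unit vectors $f,f'$,
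\[
\iint|\langle\pi_\zeta(e^{su}e^{s'u'})f,f'\rangle|^2\,ds\,ds'\ll\|\zeta\|^{-1}.
\]
Replace $f$ by $\pi_\zeta(n)f$ and integrate over $n$. We find that $|\langle\pi_\zeta(\cdot)f,f'\rangle|^2$ has integral at most $R^C/\|\zeta\|$ over the image of $N(R)$ in $N/N'$. By Cauchy--Schwarz, $\|\pi_\zeta(\psi)\|\le\min(1,R^C\|\zeta\|^{-1/2})$.

The Fourier transform $\psi_\zeta$ of $\psi$ along $N'$ is a vector of norm at most $R$ in $\pi_\zeta$. That of $\psi^{*(j+1)}$ is $\pi_\zeta(\psi)^j\psi_\zeta$. Take $j=\dim N'+1$ and use Plancherel's formula in $N'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:conv}]
Apply Lemma~\ref{lm:abelian} with $\eps$ small compared to $\eps_0$. Let $\psi$ be the convolution of the uniform probability measure on $N(\rho^2)$ with $(\nu*\check\nu)^{*q}$. After removing a mass $\rho^{c'}$, it satisfies the assumptions of Lemma~\ref{lm:nil} with $R=\rho^{-C\eps}$. Here $C$ does not depend on $q$, because $N$ is nilpotent. The smoothing moves a product of $q_0$ factors by an element of $N(\rho)$. By Cauchy--Schwarz,
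\[
(\nu*\check\nu)^{*qq_0}(S)\le\psi^{*q_0}(N(\rho)S)\le q_0\rho^{c'}+\rho^{\eps_0/2-C\eps}.\qedhere
\]
\end{proof}

\section{Exponential drift}\label{sc:drift}

Let $\ell$ be a large integer and $\de=e^{-\ell}$. A \emph{block} consists of $\ell$ steps of the walk. Let $W_2=W_1^\wedge$, and let $\Omega_A$ be the set of points that are $\de^{-j}$-Diophantine for $(W_2,H)$ for all $j=1,\dots,A$. We kill the walk if it lies outside $\Omega_A$ at one of the times $0,\ell,2\ell,\dots$. Let $\pr_n(Y,x)$ be the probability that the walk started at $x$ is alive and in $Y$ after $n$ blocks, and put $\pr_n(Y)=\sup_x\pr_n(Y,x)$.

By the Markov property, $\pr_n(Y)$ is non-increasing in $n$. For the same reason, the probability of ending alive in $Y$, having passed $j$ blocks earlier through a point $y$ with $\pr_j(Y,y)<\beta$, is at most $\beta$. We refer to this as \emph{pruning}.

\begin{proposition}\label{pr:walk}
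For every $\eps>0$ there exist $A,c_1>0$ such that, for $\ell$ large, $m_X(B(\de)Z)\le\de^\eps$ implies $\pr_A(Z)\le\de^{c_1}$.
\end{proposition}

\subsection{Escaping from orbits of the centralizer}
This is the only place where assumption (c) is used.

\begin{lemma}[Closing lemma]\label{lm:closeH}
There is $\kappa>0$ such that, for every large integer $n\le A$ and $y\in X$, the set $F=\{e^vy:v\in\g,\ \|v\|\le1,\ \|v^\perp\|\le\de^n\}$ satisfies $\pr_n(F)\le\de^{\kappa n}$.
\end{lemma}
\begin{proof}
Let $\theta$ be a small constant, $n_i=\lfloor\theta^{m_0+1-i}n\rfloor$, $\kappa=\theta^{m_0+1}$ and $\beta=\de^{\kappa n}$. Suppose that $\pr_n(F)>\beta$. By pruning, some trajectory ends at a point $z\in F$ and has the following property for each $i\le m_0$. The product $h_i$ of its last $n_i$ blocks has norm at most $\de^{-Cn_i}$, and $x_i=h_i^{-1}z\in\Omega_A$ satisfies $\pr_{n_i}(F,x_i)\gg\beta$.

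The set $E_i=\{g:\|g\|\le\de^{-Cn_i},\ gx_i\in F\}$ then has $\mu^{*n_i\ell}$-measure $\gg\beta$. For $g\in E_i$, write $gx_i=bz$, where $b=e^ve^{-v'}$ with $v,v'$ as in the definition of $F$. The element $\gamma=b^{-1}gh_i^{-1}$ fixes $z$, and $\df_\h(\Ad\gamma)\le\de^{n-Cn_i}$. Since $\h$ is not an ideal, Lemma~\ref{lm:algebra} applies at $z$. Translating its vector by $h_{i+1}^{-1}$, we get $i$ and a nonzero $p\in(W_0)_{x_{i+1}}$ with $\|gp\|\le\de^{-Cn_i}$ for all $g\in E_{i+1}$.

By \eqref{eq:LD}, some $g\in E_{i+1}$ expands $p^\perp$ by $\de^{-cn_{i+1}}$. Hence $\|p\|\le\de^{-Cn_i}$ and $\|p^\perp\|\le\de^{cn_{i+1}-Cn_i}$. For $\theta$ small, this contradicts $x_{i+1}\in\Omega_A$.
\end{proof}

\subsection{Frames}
Fix $Z$ as in Proposition~\ref{pr:walk}. Theorem~\ref{thm:unip}, used at scale $\de/2$, gives an integer $B_0$ and $c_0\in(0,1)$ such that, for nilpotent $w$,
\begin{equation}\label{eq:useU}
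|\{s\in[-1,1]:e^{sw}z\in B(\de/2)Z\}|\ll\de^{c_0}
\end{equation}
whenever $\max(\|p\|,\|wp\|)\ge\de^{-B_0}/2$ for all nonzero $p\in(W_1)_z$.

We choose integers $B_1,B_2,b,b_1,b_2$, each large in terms of the previous ones. After $B_2$ is chosen, apply Proposition~\ref{pr:conv} at the scale $\de^{B_2}$, with $\eps_0=c_0/(CB_2)$. It gives $q$ and $c_2$, and we put $c_3=B_2c_2/q$. We may assume $c_3\le1$, and we let $c_4=c_3/C$ be much smaller. Finally set $\rho=\de^{b_1}$ and $a=e^{b\ell\la}$.

A \emph{frame} is a coset in $H/N$, represented by $h=ke^\si$ with $k\in K$, $\si\in\fa$. A \emph{state} is a pair $(z,h)$ of a point and a frame. The walk acts diagonally on states, and $\pr_n$ is defined as before. We identify a state with its coordinates
\[
(h^{-1}z,k,\si)\in X\times K\times\fa,
\]
and use the product distance and measure in these coordinates. For $g\in G$, we write $g\cdot y$ for the action on the first coordinate alone; it preserves the measure. Let $Y^{(r)}$ be the $r$-neighborhood of a set $Y$ of states, and $\cN(Y)$ its $\rho$-covering number. Define
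\[
Y_0=\{(z,ke^\si):z\in Z\cap\Omega_A,\ \|\si-b\ell\la\|\le\ell\}.
\]
For $Y\subset Y_0^{(2\rho)}$, Lemma~\ref{lm:thick} shows that $\cN(Y)$ is comparable to the measure of $Y^{(\rho)}$ divided by that of a $\rho$-ball. In particular $\cN(Y_0)\le\rho^{-C}$.

\begin{proposition}[Shrinking a visited set]\label{pr:dec}
There is $c_5>0$ such that for every integer $r$ there exist $r'$ and $c'>0$ with the following property. Let $A\ge r'$ and $Y\subset Y_0^{(\rho)}$, with $\pr_{r'}(Y)\ge\beta\ge\de^{c'}$. Then some $Y'\subset Y^{(\de\rho)}$ satisfies
\[
\cN(Y')\le\de^{c_5}\cN(Y)\quad\text{and}\quad\pr_r(Y')\gg\beta^2.
\]
\end{proposition}

\begin{proof}[Deduction of Proposition~\ref{pr:walk}]
Choose $J$ with $\de^{Jc_5}\rho^{-C}<1$. Iterate the map $r\mapsto r'$, which we may assume increasing, $J$ times from $r=1$, and call the result $A$. Suppose that $\pr_A(Z)>\de^{c_1}$ with $c_1$ very small. Starting with the frame $e^{(b-A)\ell\la}$ and using \eqref{eq:LD}, we get $\pr_A(Y_0)\gg\de^{c_1}$. Then $J$ applications of Proposition~\ref{pr:dec} give a nonempty set with $\cN<1$.
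\end{proof}

We now prove Proposition~\ref{pr:dec}. Let $n_0$ be large in terms of $r$ and $b_2$, let $n_1$ be large in terms of $n_0$, and put $r'=2n_1$. The exponent $c'$ is chosen last, so that every event whose probability is bounded by a fixed power of $\de$ is negligible compared to $\beta^2$. Write $Y^+=Y^{(\de\rho)}$.

\subsection{A transversal pair}
The space $\fn_0=\bigoplus_{\chi\ne0}\pi_\chi(\g)$ consists of the $N$-fixed vectors of positive weight, so it is a subalgebra of nilpotent elements. For $v\in\g$, put $v_{\rm low}=v-\sum_\chi\pi_\chi v$. For $\si\in\fa$, define
\[
|v|_\si=\de^{-b_2}\|v^H\|+\sum_{\chi\ne0}e^{-\chi(\si)}\|v^{(\chi)}\|.
\]
We use this norm only when
\begin{equation}\label{eq:window}
\|\si-(b-j)\ell\la\|\le4\ell\quad\text{for some }j\in[n_0,n_1].
\end{equation}
Then $-\si$ lies in the Weyl chamber and all the coefficients are at least $\de^{-b_2}$. The highest weights occurring in $[\g^{(\chi)},\g^{(\chi')}]$ are at most $\chi+\chi'$, so $|[v,v']|_\si\le C|v|_\si|v'|_\si$. Hence there is a constant $c_*\in(0,1)$ such that $|\log(e^ve^{-v'})|_\si\le2|v-v'|_\si$ whenever $|v|_\si,|v'|_\si\le c_*$. Call $x$ and $x'$ \emph{$\si$-close} if $x'=e^vx$ with $|v|_\si\le c_*$.

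\begin{lemma}\label{lm:pairH}
There exist $j$ and a frame $h=ke^\si$ satisfying \eqref{eq:window}, a point $x$, and $v\in\g$ with $|v|_\si\le1$ and $|v_{\rm low}|_\si\ge\de^C$, such that the following holds. With probability $\gg\beta^2$, the same $j$ blocks lead both $(x,h)$ and $(ke^vk^{-1}x,h)$ alive into $Y^+$.
\end{lemma}
\begin{proof}
\underline{Step 1:} Find many starting points with one frame.\\
By pruning, the set of states $y$ with $\pr_{n_1}(Y,y)\ge\beta/2$ has $\pr_{n_1}\ge\beta/2$. By \eqref{eq:LD}, their frames satisfy $\|\si-(b-n_1)\ell\la\|\le3\ell$. Restrict to a ball of radius $\de^{b_2}$ in $K\times\fa$, with center $h_{n_1}$, and project to $X$. For a suitable ball, this gives a set $F\subset X$ with $\pr_{n_1}(F)\ge\de^{Cb_2}$.

We can replace all these frames by $h_{n_1}$. Indeed, suppose that $gk=k_te^{\si_t}n_t$, with $\|n_t\|\le\de^{-1}$ and $\si_t$ in the Weyl chamber, and let $u\in K$ be $\de^{b_2}$-close to $1$. Write $n_tun_t^{-1}=u'n'$, with $n'\in N$ and $u'$ in the opposite minimal parabolic subgroup. Then $gkuN=k_t(e^{\si_t}u'e^{-\si_t})e^{\si_t}N$, and the bracket is $\de^{b_2-C}$-close to $1$. So the final state moves by at most $\de^{b_2-Cb}<\de\rho$. Hence $\pr_{n_1}(Y^+,(x,h_{n_1}))\ge\beta/3$ for all $x\in F$.

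Write $\si^{n_1}$ for the $\fa$-coordinate of $h_{n_1}$. Lemma~\ref{lm:closeH}, with $n=\lfloor cn_1\rfloor$, shows that $F$ contains $\de^{-cn_1}$ points, no two of which are $\si^{n_1}$-close.

\smallskip\noindent\underline{Step 2:} Let them merge.\\
By pruning and Fubini's theorem, there are a word of $n_1$ blocks, each of norm at most $\de^{-C}$, and a proportion $\gg\beta$ of these points with the following property. For every $j$, the state reached $j$ blocks before the end satisfies $\pr_j(Y^+,\cdot)\gg\beta$. These states have a common frame $k^je^{\si^j}$, which satisfies \eqref{eq:window} for $j\ge n_0$, by \eqref{eq:LD}.

Let $M_j$ be the largest number of these points, at that time, no two of which are $\si^j$-close. Then $M_{n_1}\ge\de^{-cn_1}$, while $M_{n_0}\le\de^{-Cn_0}$ because $X$ has finite volume. So $M_{j+1}\ge\de^{-c}M_j$ for some $j\in[n_0,n_1)$. The points close to a given one split into $O(1)$ parts, in each of which any two points differ by $e^v$ with $|v|_{\si^j}\le c_*/2$. So we obtain $\gg\de^{-c}$ trajectories which lie in one such part $j$ blocks before the end, and no two of which were close one block earlier. By Cauchy--Schwarz, two of these points, $x$ and $ke^vk^{-1}x$ with $k=k^j$, are led into $Y^+$ by the same fresh $j$ blocks with probability $\gg\beta^2$.

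\smallskip\noindent\underline{Step 3:} Check transversality.\\
One block earlier, the displacement was $K$-conjugate to $\Ad(n^{-1}e^{\si^{j+1}-\si^j})v$, for some $n\in N$ with $\|n\|\le\de^{-C}$. Its $\si^{j+1}$-norm exceeds $c_*$. The $N$-fixed part of $v$ contributes at most $c_*/2$ to this norm, and $v_{\rm low}$ at most $\de^{-C}|v_{\rm low}|_{\si^j}$. So $|v_{\rm low}|_{\si^j}\ge\de^C$.
\end{proof}

\subsection{The drift is almost a homomorphism}
Let $j,k,\si,x,v$ be given by Lemma~\ref{lm:pairH}. We count time from this moment, and define $k_t,\si_t,n_t$ from $k$. After $t$ steps the common frame is $k_te^{\si_t+\si}$. The two states $y_t$ and $y'_t$ are related by $y'_t=\exp(\Ad(e^{-\si}n_t)v)\cdot y_t$. Consider the polynomial map
\[
Q\colon N\to\fn_0,\qquad Q(n)=\sum_{\chi\ne0}e^{-\chi(\si)}\pi_\chi\Ad(n)v.
\]
Its coefficients are $O(1)$. The lower weights contribute at most $\de^{cn_0}\|n\|^C$, so
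\begin{equation}\label{eq:drift}
\Ad(e^{-\si}n)v=Q(n)+O(\de^{b_2})\qquad(\|n\|\le\de^{-C}).
\end{equation}
By \eqref{eq:top} and Lemma~\ref{lm:pairH}, $\max_{N(1)}\|Q-Q(1)\|\ge\de^C$.

\begin{lemma}\label{lm:hom}
There is a multiple $t_1\le Cb\ell$ of $\ell$, and a choice of the first $t_1$ steps, after which the event of Lemma~\ref{lm:pairH} still has probability $\gg\beta^2$ and the following holds. Put
\[
\Phi(n)=\exp Q(e^{-\si_{t_1}}ne^{\si_{t_1}}n_{t_1}).
\]
Then $\|\Phi(n)\|\le\de^{-Cc_4}$ on $N(\de^{-1})$. Moreover, there is a linear map $\iota_0\colon\fn\to\fn_0$ with $\de^{-B_1+C}\le\|\iota_0\|\le\de^{-B_1-C}$, such that $\iota=\exp\circ\,\iota_0\circ\log$ satisfies
\begin{equation}\label{eq:hom}
a\,\Phi(nn')\Phi(n')^{-1}a^{-1}\in B(\de^{b/C})\,\iota(n)\qquad(n,n'\in N(\de^{-1})).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Psi(n)=ae^{Q(n)}a^{-1}$. For $u\in\fn$, consider the polynomial map
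\[
\omega_u(n)=\tfrac d{ds}\big|_{s=0}\Psi(e^{su}n)\Psi(n)^{-1}\in\fn_0.
\]
Let $u$ run over a basis of root vectors, with roots $\alpha_u$, and set $M(t)=\max_ue^{-t\alpha_u(\la)}\|\omega_u\|$. Since $\Ad a$ expands $\fn_0$ by at least $\de^{-cb}$, the lower bound on $Q-Q(1)$ gives $\de^{-b/C}\le M(0)\le\de^{-Cb}$. So there is a multiple $t_1$ of $\ell$ with $\de^{-B_1}\le M(t_1)\le\de^{-B_1-C}$, and $b\ell/C\le t_1\le Cb\ell$.

By \eqref{eq:LD}, \eqref{eq:tail} and \eqref{eq:nonconc}, outside a negligible event,
\[
\|\si_{t_1}-t_1\la\|\le\ell,\qquad\|n_{t_1}\|\le\de^{-c_4},\qquad\|\omega_u(n_{t_1})\|\ge\de\|\omega_u\|\ \text{ for each basis vector }u.
\]
Fix first steps with these properties for which the conditional probability is $\gg\beta^2$. Define $\iota_0(u)=\omega_{\Ad(e^{-\si_{t_1}})u}(n_{t_1})$. It has the stated norm.

For $n\in N(\de^{-C})$, the argument of $Q$ in $\Phi(n)$ is within $\de^{b/C}$ of $n_{t_1}$. This gives the bound on $\Phi$. It also shows that the right logarithmic derivative of $a\Phi a^{-1}$ at $n$ is $\iota_0+O(\de^{b/C-B_1-C})$. Integrate along $s\mapsto e^{s\log n}n'$. In the nilpotent group $\exp\fn_0$, the error is multiplied by at most $\de^{-CB_1}$. Since $b$ is large, \eqref{eq:hom} follows.
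\end{proof}

In particular, $\iota(nn')\in B(\de^{b/C})\iota(n)\iota(n')$ as long as $n,n',nn'\in N(\de^{-1})$.

Fix a unit $u\in\fn$ with $\|\iota_0u\|=\|\iota_0\|$. For a frame $h$, put $w(h)=\Ad(ha^{-1})\iota_0u$. This nilpotent element depends only on $hN$, and $w(gh)=\Ad(g)w(h)$. On $Y^+$ we have $\|ha^{-1}\|\le\de^{-C}$, so $\|w(h)\|\ge\de^{-B_1+C}$. Let $Y_1$ be the set of $(z,h)\in Y^+$ such that
\begin{equation}\label{eq:Y1}
\max(\|p\|,\|w(h)p\|)\ge\de^{-B_0}\quad\text{for all nonzero }p\in(W_1)_z.
\end{equation}
Apply Lemma~\ref{lm:avoid}(iii), with $R=\de^{-B_0}$, to the last $D_1B_0$ blocks. Since $B_1$ is large, the probability of ending alive in $Y^+\setminus Y_1$ is negligible.

\subsection{End of the proof of Proposition~\ref{pr:dec}}
For $n\in N(\de^{-1})$, let
\[
Y(n)=\{y\in Y_1:\Phi(n)^{-1}\cdot y\in Y^{(2\rho)}\}.
\]

\begin{lemma}\label{lm:overlap}
There is $c_5>0$, depending only on $c_3$, such that for every $k'\in K$, the set of $n\in N(\de^{-1})$ with $\cN(Y(n))>\de^{c_5}\cN(Y)$ has $\nu_{k'}$-measure at most $\de^{c_5}$.
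\end{lemma}
\begin{proof}
Let $f_1$ be the indicator function of $Y_1^{(\rho)}$, and $f_2$ that of $Y^{(\de^{-Cc_4}\rho)}$. Let $\nu$ be one of the components of $\nu_{k'}$ given by Proposition~\ref{pr:conv}, and put $Tf(y)=\int f(\Phi(n)^{-1}\cdot y)\,d\nu(n)$. By the bound on $\Phi$, the $\nu$-average of the measure of $Y(n)^{(\rho)}$ is at most $\langle f_1,Tf_2\rangle$. We claim that
\begin{equation}\label{eq:TT}
(TT^*)^qf_1(y)\le\de^{qc_3}\qquad\text{for all }y\in Y_1^{(\rho)}.
\end{equation}
Granting this, the spectral theorem gives $\|T^*f_1\|^2\le\de^{c_3}\|f_1\|^2$. So the $\nu$-average of $\cN(Y(n))$ is $O(\de^{c_3/2-Cc_4}\cN(Y))$. The lemma follows by summing over the components and applying Markov's inequality.

To prove \eqref{eq:TT}, write $y=(z,h)$ and $h'=ha^{-1}$, and set $z_n=h'\iota(n)h'^{-1}z$. The left-hand side is the probability that $\prod_{i=1}^q\Phi(n_i)\Phi(n_i')^{-1}\cdot y\in Y_1^{(\rho)}$, where the $n_i,n'_i$ are independent with law $\nu$. Let $n=\prod n_in_i'^{-1}$. By the choice of $\eps_0$, all partial products lie in $N(\de^{-1/2})$. By \eqref{eq:hom}, the state in question has frame $h$, and its point is within $\de^{b/C}$ of $z_n$. Let $S$ be the set of all $n$ that arise from this event, and let $S^+=N(\de^{B_2})S$.

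Let $n\in S^+$. Then the pair $(z_n,w(h))$ is within $\de^{B_2-CB_1}$ of a pair $(z'',w(h''))$ with $(z'',h'')\in Y_1$. So $z_n\in B(\de/4)Z$, and $(z_n,h)$ satisfies \eqref{eq:Y1} up to a factor $2$. Also, for $|s|\le1$, the point $z_{e^{su}n}$ is within $\de/4$ of $e^{sw(h)}z_n$. By \eqref{eq:useU},
\[
|\{s\in[-1,1]:e^{su}n\in S^+\}|\ll\de^{c_0}\qquad(n\in S^+).
\]
Integrating over the cosets of $\exp(\R u)$, we get $|N(1)n\cap S^+|\ll\de^{c_0}$ for all $n\in N$. Proposition~\ref{pr:conv} now gives \eqref{eq:TT}.
\end{proof}

Let $n'_s$ and $n'_\infty$ be defined by \eqref{eq:cocycle} from the steps after $t_1$, continued indefinitely. Let $t_2=Cb_2\ell$, a multiple of $\ell$, and let $t=j\ell$ be the final time. By \eqref{eq:tail} and Lemma~\ref{lm:overlap}, the following hold together with probability $\gg\beta^2$:
\begin{itemize}
\item both walks are alive at time $t$, with $y_t\in Y^+$ and $y'_t\in Y_1$;
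\item $n'_\infty\in N(\de^{-1})$ and $\cN(Y(n'_\infty))\le\de^{c_5}\cN(Y)$;
\item $\|n'_s-n'_\infty\|\le\de^{b_2}$ for all $s\ge t_2$.
\end{itemize}
Fix the next $t_2$ steps so that this event keeps probability $\gg\beta^2$, and let $n$ be one value of $n'_\infty$ on it. On the whole event, $n'_{t-t_1}$ is within $O(\de^{b_2})$ of $n$. By \eqref{eq:drift}, $\Phi(n)^{-1}\cdot y'_t$ is within $\de^{b_2-C}<\rho$ of $y_t$. Hence $y'_t\in Y(n)$. At least $r$ blocks remain free, because $n_0$ is large. So $\pr_r(Y(n))\gg\beta^2$, and we take $Y'=Y(n)$.\qed

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $W=W_2^\wedge$. Let $\de=e^{-\ell}$, with $\ell$ a large integer. We show that $\mathcal D_n(x)\ll\de^c$, provided that
\begin{equation}\label{eq:noobs}
\max(\|p^H\|,e^{\gamma n/2}\|p^\perp\|)\ge\de^{-A'}\quad\text{for all nonzero }p\in W_x,
\end{equation}
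where $A'$ is a large constant. The theorem follows on replacing $\de$ by a power.

Let $\|f\|_{\rm Lip}\le2$ and $m_X(f)=0$, and put $f_t(z)=\int f(gz)\,d\mu^{*t}(g)$. For independent $g,g'$ with law $\mu^{*t}$, we have $\|g'g^{-1}\|\ge e^{ct}$ except with probability $O(e^{-ct})$. This follows from \eqref{eq:LD}, applied to $\Ad(g^{-1})p$ for a unit $p\in\h$ with $\|\Ad(g^{-1})p\|\ge1$. By \eqref{eq:mix}, $\|f_t\|_2^2\ll e^{-4\kappa t}$ for some $\kappa>0$. By (a), $|f_t(z)-f_t(z')|\ll e^{Ct}\dist(z,z')^c$.

Let $t=\lfloor\alpha\ell\rfloor$ with $\alpha>0$ a small constant, and $Z=\{|f_t|\ge2e^{-\kappa t}\}$. Then $|f_t|\ge e^{-\kappa t}$ on $B(\de)Z$, so $m_X(B(\de)Z)\le\de^\eps$ with $\eps=\kappa\alpha$. Let $A$ and $c_1$ be given by Proposition~\ref{pr:walk}.

Applying \eqref{eq:noobs} to a shortest vector shows that $n\ge2(A+1)\ell$. By Lemma~\ref{lm:avoid}(i), with probability $1-O(\de^c)$ the walk lies in $\Omega_A$ at all the times $n-t-j\ell$, $0\le j\le A$. Hence $\mu^{*(n-t)}*\de_x(Z)\ll\de^c+\de^{c_1}$. Therefore $|\mu^{*n}*\de_x(f)|=|\mu^{*(n-t)}*\de_x(f_t)|\ll\de^c$.
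\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:easy}]
Let $p_0\in W_\Z$ be nonzero. Its stabilizer $M$ in $G$ is a proper subgroup, and $M\Gamma$ is closed because $\Gamma p_0$ is discrete. Since $Hx$ is dense, $H$ does not fix $gp_0$. Liouville's inequality, applied to the vectors $wgp_0$ with $w$ in an algebraic basis of $\h$, gives $\dist(gp_0,W^H)\gg\|p_0\|^{-B}$ for some $B=B(g,H)$. Theorem~\ref{thm:main} then forces $\de$ to be exponentially small in $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
Let $p=gp_0$ be given by Theorem~\ref{thm:main}, let $R=\|g\|/\de$, and let $\mathbf M$ be the stabilizer of $p_0$. Its orbit is closed, as above. Its Lie algebra $\fm$ is the kernel of $w\mapsto wp_0$, a rational linear map with bounded denominators and norm at most $R^C$. So $\mathbf M$ has height at most $R^C$, and the nonzero singular values of this map are at least $R^{-C}$. Thus the unit ball of $\h$ lies within $\eta=R^Ce^{-n/C}$ of $\Ad(g)\fm$.

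Suppose that subalgebras $\fm_i$ of $\g$ converge to a subalgebra containing $\h$. Semisimple subalgebras are stable under deformations of the ambient bracket \cite{PR}, so the inclusion of $\h$ is a limit of homomorphisms $\h\to\fm_i$. Since $H^1(\h,\g)=0$, these have the form $\Ad(u_i)$ with $u_i\to1$. By \L ojasiewicz's inequality, this semialgebraic statement holds with a H\"older modulus. So $\Ad(u)\h\subset\Ad(g)\fm$ for some $u\in B(\eta^c)$, and we take $g'=u^{-1}g$.
\end{proof}

\section{Conclusion}

We end with three questions that this paper does not answer.

\subsection{Normal subgroups}
If $H=G$, finite orbits are an obstruction that no vector of a module detects, so Theorem~\ref{thm:main} cannot hold as stated. Assumption (c) enters only through Lemma~\ref{lm:closeH}. A substitute for that lemma is what is needed to treat, for example, a walk on one factor of $\SL_2(\R)\times\SL_2(\R)$.

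\subsection{Intermediate orbits}
When the walk starts near a closed orbit of an intermediate group, one expects it to equidistribute first in that orbit. To prove this by the present method, one would need Theorem~\ref{thm:unip} for groups that are neither $\Q$-simple nor reductive, with polynomial dependence on their height.

\subsection{The exponent}
The rate we obtain is extremely small, because each iteration squares the relevant probability. It would be interesting to know how the true rate at an algebraic point compares with the spectral radius of $\mu$ on $L^2_0(X)$.

\end{document}
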